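\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\def\s{\sigma}
\def\E{\mathbb E}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}

\begin{document}
\title[Extremality of the free state on hyperbolic lattices]{The exact extremality threshold of the free Ising state on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free Ising state on the Cayley tree of order $k$ is extreme if and only if $k\tanh^2\beta\le1$. We extend this theorem to every Cayley graph of a non-elementary hyperbolic group and to every regular tiling of the hyperbolic plane. The free state is extreme if and only if the sum of the squared two-point function over the sphere of radius $n$ does not grow exponentially in $n$. This defines a threshold $\beta_*$, which is strictly larger than the uniqueness threshold, and the state is still extreme at $\beta_*$. Below $\beta_*$ the extreme Gibbs measures are exactly the limits of finite-volume measures with deterministic boundary conditions. On regular tilings we show that the free state undergoes three distinct transitions.
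\end{abstract}
\maketitle

\section{Introduction}

The translation-invariant splitting Gibbs measures of the $q$-state Potts model on a Cayley tree were classified in \cite{KRK}. K\"ulske and Rozikov \cite{KR} then asked which of them are pure phases, that is, extreme in the set of all Gibbs measures. They obtained non-extremality from the Kesten--Stigum bound \cite{KS} and extremality from the criterion of \cite{MSW}, with a gap between the two ranges.

The prototype of a complete answer is the theorem of Bleher, Ruiz and Zagrebnov \cite{BRZ} and Ioffe \cite{Io}: the free Ising state on the Cayley tree of order $k$ is extreme if and only if $k\tanh^2\beta\le 1$. It was extended to arbitrary trees in \cite{EKPS,PP}. The analogous statement fails for $q\ge5$ \cite{Sly}, and has recently been established for $q=3,4$ in \cite{OA}.

All of these results use the tree recursion. On a graph with cycles there is no transition matrix and no second eigenvalue. It is not even clear that the temperatures at which the free state is extreme form an interval. The natural examples are the hyperbolic lattices. They have many pure phases at low temperature \cite{SS,DCL}, and on some of them there is an intermediate range in which the free state is not the mixture of the plus and minus states \cite{Wu,Sch}; see \cite{BKMP} for the dynamics. To our knowledge the extremality threshold has not been identified on any one-ended hyperbolic lattice.

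In this paper we identify it on all of them. Put
\[
\kappa(\beta)=\lim_{n\to\infty}\Big(\sum_{x:\,d(o,x)=n}\langle\s_o\s_x\rangle_{\beta,\rm free}^2\Big)^{1/n},
\]
which equals $k\tanh^2\beta$ on the Cayley tree. Our main result, Theorem \ref{main}, says that
\[
\text{\it the free Ising state is extreme if and only if }\ \kappa(\beta)\le1 .
\]
This holds exactly on an interval $[0,\beta_*]$, and $\beta_*$ is strictly larger than the uniqueness threshold $\beta_c$. For $\beta<\beta_*$ we also determine which boundary conditions produce pure phases: all deterministic ones do. The non-extremality half of the theorem holds for every $q$. The extremality half is proved for $q=2$ only.

The paper is organized as follows. Section 2 fixes notation and lists the results that we quote.

Section 3 studies the two-point function up to and including $\beta_*$. We prove that it is multiplicative along geodesics, up to constants. For Green functions of random walks this is Ancona's inequality, proved at the spectral radius by Gou\"ezel and Lalley \cite{GL} and Gou\"ezel \cite{Go}. We borrow their concatenation and random barrier arguments, and replace the Markov property of the walk by a chain rule for Aizenman's backbone \cite{Ai}. The inequality $\beta_c<\beta_*$ is an Ising counterpart of a theorem of Hutchcroft on percolation \cite{Hu1}.

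Section 4 gives the Kesten--Stigum bound on hyperbolic lattices. The argument is a variant of one of Sly, presented in \cite{Ly}, combined with the rapid decay property.

Section 5 states the main results and proves extremality. The starting point is the correlation inequality of Ding, Song and Sun \cite{DSS}, which quickly settles the case $\kappa<1$. When $\kappa=1$ the resulting bound diverges. We then reveal a sparse random set of spins, as in the pinning lemma of \cite{Mo}. This makes the covariance operator bounded, and an inequality from Section 3 turns that into the required decay.

\section{Preliminaries}

{\it Hyperbolic lattices.} Let $X$ be a connected locally finite graph with vertex set $V$, distance $d$ and root $o$. Write $|x|=d(o,x)$, $W_n=\{x:|x|=n\}$ and $V_n=\{x:|x|\le n\}$.

We call $X$ a {\it hyperbolic lattice} if a non-elementary word-hyperbolic group $\Gamma$ acts on $X$ by automorphisms, transitively on $V$ and with finite stabilizers. Examples are all Cayley graphs of such groups, among them the Cayley trees of order $k\ge2$, and the graphs of all regular tilings of the hyperbolic plane. We denote the degree by $\Delta$ and the order of a stabilizer by $h$. For each $y\in V$ we fix $\gamma_y\in\Gamma$ with $\gamma_yo=y$. The letters $c,C$ denote positive constants which may change from line to line.

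We use standard facts from \cite{GH}. The spheres $W_n$ grow exponentially. For some $\delta>0$ the Gromov product $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$ satisfies
\begin{equation}\label{hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta .
\end{equation}
Every geodesic from $x$ to $y$ passes within distance $(x|y)_w+C$ of $w$. We write $(x|y)=(x|y)_o$. By the chain construction of visual metrics \cite[Chapter 7]{GH}, there is $\alpha>0$ such that for all $m\ge1$ and $w_0,\dots,w_m\in V$,
\begin{equation}\label{vis}
\sum_{i=1}^m e^{-\alpha(w_{i-1}|w_i)}\ge\tfrac12e^{-\alpha(w_0|w_m)}.
\end{equation}

The next lemma is a version of a lemma in \cite{Go}.

\begin{lemma}\label{conn}
There are a finite set $\Sigma\subset\Gamma$ and a constant $C_1$ such that for all $a,g_1,g_2\in V$ some $s\in\Sigma$ satisfies $(g_1|sa)\le C_1$, $(g_2|sa)\le C_1$ and $|sa|\ge|a|+2C_1$.
\end{lemma}

\begin{proof}
Take four loxodromic elements with eight distinct fixed points at infinity, and let $s_1,\dots,s_4$ be high powers of them. Then, for some $D$, we have $(s_io|s_jo)\le D$ and $(s_i^{-1}o|s_j^{-1}o)\le D$ for $i\ne j$, and $|s_io|>4D+6\delta$.

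By \eqref{hyp}, each of the quantities $(s_i^{-1}o|a)$, $(s_io|g_1)$, $(s_io|g_2)$ exceeds $D+\delta$ for at most one $i$. Choose $s=s_i$ for which none does. Then $(so|sa)=|so|-(s^{-1}o|a)>D+2\delta$, so \eqref{hyp} gives $(g_j|sa)\le D+2\delta=:C_1$ for $j=1,2$. Finally $|sa|=|so|+|a|-2(s^{-1}o|a)\ge|a|+2C_1$.
\end{proof}

{\it Invariant kernels.} A kernel $f:V^2\to\mathbb R$ is {\it invariant} if $f(\gamma x,\gamma y)=f(x,y)$ for all $\gamma\in\Gamma$. Write $\langle f,g\rangle=\sum_xf(o,x)g(o,x)$, and let $\|f\|$ be the operator norm on $\ell^2(V)$. Since stabilizers are finite, $f\mapsto f(o,o)$ is a trace on the bounded invariant kernels. If $f,g$ are two such kernels and $g$ is positive semidefinite, it follows that
\begin{equation}\label{tr}
|\langle f,g\rangle|=|(g^{1/2}fg^{1/2})(o,o)|\le\|f\|\,g(o,o).
\end{equation}
Hyperbolic groups have the rapid decay property \cite{Jo,Ha}. Applied to the function $\gamma\mapsto f(o,\gamma o)$, it gives $r<\infty$ such that every invariant $f$ which vanishes at distances greater than $n$ satisfies
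\begin{equation}\label{rd}
\|f\|\le C(n+1)^r\langle f,f\rangle^{1/2}.
\end{equation}

{\it Ising model.} For finite $\Lambda\subset V$ consider the measure on $\{-1,1\}^\Lambda$ proportional to
\[
\exp\Big(\beta\sum_{\langle x,y\rangle\subset\Lambda}\s_x\s_y+\sum_{x\in\Lambda}g_x\s_x\Big),\qquad\beta\ge0 .
\]
A {\it limit state} is a weak limit of such measures along a sequence $\Lambda\uparrow V$, with deterministic fields $g$ supported on the inner boundary of $\Lambda$. Every deterministic boundary condition is of this form. Limit states are Gibbs measures and satisfy the FKG inequality, also after conditioning on finitely many spins. A Gibbs measure is extreme if and only if its tail $\s$-algebra is trivial, and every extreme Gibbs measure is a limit state \cite[Theorems 7.7 and 7.12]{Ge}.

The choice $g=0$ gives the {\it free state} $\mu_\beta$. Let $G(x,y)=G_\beta(x,y)=\mu_\beta(\s_x\s_y)$, and let $G_\Lambda$ be the finite-volume version. By Griffiths' inequalities, $G_\Lambda\uparrow G$, the kernel $G_\beta$ is nondecreasing in $\beta$, the map $\beta\mapsto\mu_\beta$ is weakly left-continuous, and
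\begin{equation}\label{gr}
G(x,z)\ge G(x,y)G(y,z),\qquad G(x,y)\ge(\tanh\beta)^{d(x,y)}.
\end{equation}
On a hyperbolic lattice the uniqueness threshold $\beta_c$ is positive, and $\sum_xG_\beta(o,x)<\infty$ for $\beta<\beta_c$ \cite{DT}.

We use the following case of the main theorem of \cite{DSS}.

\begin{thm}[Ding--Song--Sun]\label{dss}
For a ferromagnetic Ising model on a finite graph, with arbitrary external fields $g$,
\[
\tfrac12\big(\langle\s_x\mid\s_y=1\rangle_g-\langle\s_x\mid\s_y=-1\rangle_g\big)\le\langle\s_x\s_y\rangle_0 .
\]
\end{thm}

\section{The two-point function up to the threshold}

In this section $X$ is a hyperbolic lattice. Put
\[
b_n(\beta)=\sum_{x\in W_n}G_\beta(o,x)^2,\qquad \kappa(\beta)=\lim_{n\to\infty} b_n(\beta)^{1/n},\qquad\beta_*=\sup\{\beta:\kappa(\beta)\le1\}.
\]
The limit exists by Lemma \ref{super} below.

\begin{thm}\label{two}
We have $\beta_c<\beta_*<\infty$. Moreover $\kappa(\beta)<1$ for $\beta<\beta_*$, $\kappa(\beta_*)=1$, and $\kappa(\beta)>1$ for $\beta>\beta_*$. At $\beta=\beta_*$ the following hold.
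\begin{itemize}
\item[(a)] $b_n\le C$ for all $n$.
\item[(b)] $G(x,z)\le C\,G(x,y)G(y,z)$ whenever $y$ lies on a geodesic from $x$ to $z$.
\item[(c)] $\sum_x(|x|+1)G(o,x)f(o,x)\le C\|f\|$ for every bounded invariant kernel $f\ge0$.
\item[(d)] $G(o,x)\le Ce^{-c|x|}$.
\end{itemize}
\end{thm}

The proof comes after three lemmas.

\begin{lemma}\label{super}
Let $p\in\{1,2\}$, $\beta\ge\beta_0>0$ and $a_n=\sum_{x\in W_n}G_\beta(o,x)^p$. Then $\rho=\lim a_n^{1/n}$ exists and $a_n\le C\rho^n$, where $C$ depends only on $X$ and $\beta_0$.
\end{lemma}

\begin{proof}
Let $x\in W_n$ and $a\in W_m$. Lemma \ref{conn} gives $s\in\Sigma$ such that $v=\gamma_xsa$ satisfies $(o|v)_x\le C_1$ and $n+m\le|v|\le n+m+C$. By \eqref{gr}, $G(o,v)\ge cG(o,x)G(o,a)$.

The vertex $x$ lies within bounded distance of the $n$-th vertex of a fixed geodesic from $o$ to $v$. So each $v$ comes from boundedly many pairs $(x,a)$. Since $a_{j+1}\le Ca_j$ by \eqref{gr}, we get $a_na_m\le Ca_{n+m}$. Now apply Fekete's lemma.
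\end{proof}

The function $\kappa$ is nondecreasing. It is at most $1$ below $\beta_c$, and by \eqref{gr} it exceeds $1$ for large $\beta$. Hence $\beta_c\le\beta_*<\infty$. Lemma \ref{super} bounds $b_n(\beta)$ uniformly in $n$ and in $\beta\in[\beta_c/2,\beta_*)$. Left-continuity then gives part (a) of Theorem \ref{two}.

\begin{lemma}\label{bb}
For $\beta>0$ and $x\ne z$ there is a random finite path $\omega$ from $x$ to $z$ such that for all $w_1,\dots,w_m\in V$,
\[
\mathbb P(\omega\text{ visits }w_1,\dots,w_m\text{ in this order})\le2\,\frac{G(x,w_1)G(w_1,w_2)\cdots G(w_m,z)}{G(x,z)} .
\]
Here consecutive visits are allowed to occur at the same time.
\end{lemma}

\begin{proof}
This is the chain rule for the backbone of \cite{Ai}. For a finite edge set $E$ let $Z_E^A=\sum_F(\tanh\beta)^{|F|}$, summed over the sets $F\subset E$ whose set of odd vertices is $A$. The two-point function of the model on $E$ is $G_E(x,z)=Z_E^{\{x\}\triangle\{z\}}/Z_E^\emptyset$.

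Order the edges. Given $F$ with odd vertices $x,z$, start at $x$. Examine the unexamined edges at the current vertex in order until one in $F$ is found, move along it, and repeat. Stop on first reaching $z$. By parity this produces a path $\omega$ from $x$ to $z$. Let $\bar\omega$ be the set of examined edges, which is determined by $\omega$. The sets $F$ that produce $\omega$ contribute $(\tanh\beta)^{|\omega|}Z^\emptyset_{E\setminus\bar\omega}/Z^\emptyset_E=:\rho_E(\omega)$ to $G_E(x,z)$.

Let $Q_E(x,w_1,\dots,w_m,z)$ be the total contribution of the paths that visit $w_1,\dots,w_m$ in order. Cut such a path at its first visit to $w_1$. The first piece $\omega_1$ is one of the paths in the expansion of $G_E(x,w_1)$, and the exploration continues by the same rule in $E\setminus\bar\omega_1$. Hence
\[
Q_E(x,w_1,\dots,w_m,z)\le\sum_{\omega_1}\rho_E(\omega_1)\,Q_{E\setminus\bar\omega_1}(w_1,w_2,\dots,w_m,z).
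\]
By induction and $G_E\le G$, this is at most $G(x,w_1)\cdots G(w_m,z)$. Choose $E$ with $G_E(x,z)\ge G(x,z)/2$, and normalize $\rho_E$.
\end{proof}

\begin{lemma}\label{bar}
Let $\beta=\beta_*$. There is $\varepsilon>0$ such that the following holds for all large $n$, with $N=\lceil e^{\varepsilon n}\rceil$. Suppose that $d(y,u),d(y,v)\in[n,5n]$ and $(u|v)_y\le2\delta$. Then there are sets $\Pi_1,\dots,\Pi_N\subset V$ such that every path from $u$ to $v$ that stays at distance at least $n$ from $y$ visits them in this order, and
\[
\sum_{w_1\in\Pi_1,\dots,w_N\in\Pi_N}G(u,w_1)G(w_1,w_2)\cdots G(w_N,v)\le e^{Cn}2^{-N}.
\]
\end{lemma}

\begin{proof}
We may take $y=o$. Let $\varphi(w)$ be the infimum of the left side of \eqref{vis} over all chains from $u$ to $w$, with $\varphi(u)=0$. Then
\[
|\varphi(w)-\varphi(w')|\le e^{-\alpha(w|w')},\qquad\varphi(v)\ge c_0:=\tfrac12e^{-2\alpha\delta}.
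\]
Put $\eta=c_0/(2N+1)$. Choose independent $\theta_i$, uniform in $[(2i-1)\eta,2i\eta]$, and let
\[
\Pi_i=\{w:\ |w|\ge n,\ |\varphi(w)-\theta_i|\le e^{\alpha(1-|w|)}\}.
\]
Neighbors $w,w'$ satisfy $(w|w')\ge|w|-1$. So on a path as in the statement, the first vertex with $\varphi\ge\theta_i$ belongs to $\Pi_i$, and the sets are visited in order. Also $\mathbb P(w\in\Pi_i)\le C\eta^{-1}e^{-\alpha|w|}$.

Let $\varepsilon<\alpha$ and let $n$ be large. If $w\in\Pi_i$ and $w'\in\Pi_{i+1}$, then $|\varphi(w)-\varphi(w')|\ge\eta/2$. Therefore $(w|w')\le\ell:=\alpha^{-1}\log(2/\eta)$. We claim that
\begin{equation}\label{pairs}
\sum_{d(w,w')=m,\ (w|w')\le\ell}G(w,w')^2\le h(m+1)\,|V_{\ell+C}|\,b_m .
\end{equation}
Indeed, each such pair has the form $(\gamma o,\gamma a)$ with $\gamma\in\Gamma$ and $a\in W_m$. The element $\gamma$ maps one of the $m+1$ vertices of a fixed geodesic from $o$ to $a$ into $V_{\ell+C}$. For given $a$ at most $h(m+1)|V_{\ell+C}|$ elements do so.

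Let $T_i$ be the restriction of $G$ to $\Pi_i\times\Pi_{i+1}$. On this set $|w|+|w'|\ge\max\{d(w,w'),2n\}$. By \eqref{pairs} and part (a), the Hilbert--Schmidt norm satisfies
\[
\E\|T_i\|_{HS}^2\le C\eta^{-2}\Delta^{\ell}\sum_{m\ge0}(m+1)e^{-\alpha\max\{m,2n\}}\le Ce^{C\varepsilon n-\alpha n},
\]
with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so small that the sum of these expectations over $1\le i<N$ tends to $0$. Since $|w|\ge d(u,w)-5n$, we also have
\[
\E\sum_{w\in\Pi_1}G(u,w)^2\le C\eta^{-1}e^{5\alpha n}\sum_mb_me^{-\alpha m}\le e^{Cn},
\]
and likewise for $v$ and $\Pi_N$. By Markov's inequality we can choose the $\theta_i$ so that every $T_i$ has norm at most $1/2$ and both end sums are at most $4e^{Cn}$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Part (a) was proved above. In the proofs of (b)--(d) we take $\beta=\beta_*$.

(b) We may assume $x\ne z$. Let $\omega$ be the path of Lemma \ref{bb}, and let $R$ be a large constant. Suppose that $d(y,\omega)>R$. Choose $y'$ on the geodesic to maximize $d(y',\omega)-d(y',y)/10$, and put $n=d(y',\omega)$. Then $n>R$ and $d(y,y')\le10n$.

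Let $x'$ be the point of the geodesic between $x$ and $y'$ at distance $\min\{3n,d(x,y')\}$ from $y'$. If $x'=x$, put $u=x$. Otherwise maximality provides $u\in\omega$ with $d(u,x')\le1.3n$. In both cases $n\le d(y',u)\le5n$ and $(u|x')_{y'}\ge n$. Define $z'$ and $v$ in the same way on the other side of $y'$. Since $(x'|z')_{y'}=0$, two applications of \eqref{hyp} give $(u|v)_{y'}\le2\delta$.

Exchanging the names of $u$ and $v$ if necessary, $\omega$ visits $u$, then the sets $\Pi_1,\dots,\Pi_N$ of Lemma \ref{bar} for $(n,y',u,v)$, and then $v$. For fixed $(n,y',u,v)$, Lemma \ref{bb} and \eqref{gr} bound the probability of this by
\[
2\,\frac{G(x,u)\,e^{Cn}2^{-N}\,G(v,z)}{G(x,z)}\le\frac{2e^{Cn}2^{-N}}{G(u,v)}\le e^{C'n}2^{-e^{\varepsilon n}} .
\]
For each $n$ there are at most $e^{Cn}$ triples $(y',u,v)$. So $\mathbb P(d(y,\omega)>R)\le1/2$ for some $R$ independent of $x,y,z$. Using Lemma \ref{bb} and \eqref{gr} once more,
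\[
\frac12\le2\sum_{w:\,d(w,y)\le R}\frac{G(x,w)G(w,z)}{G(x,z)}\le C\,\frac{G(x,y)G(y,z)}{G(x,z)} .
\]

(c) Let $B_R=b_0+\dots+b_R$. Let $F(x,y)=G(x,y)\mathbf 1\{d(x,y)\le R\}$, and let $g=F^2$ be its square as an operator. Then $g$ is invariant and positive semidefinite, and $g(o,o)=B_R$.

Fix $x\in W_n$ and a geodesic $o=y_0,\dots,y_n=x$. For $0\le j\le n$ and $a\in V$, Lemma \ref{conn} gives $s\in\Sigma$ such that $v=\gamma_{y_j}sa$ satisfies $(o|v)_{y_j}\le C_1$ and $(x|v)_{y_j}\le C_1$. By \eqref{gr} and (b),
\[
G(o,v)G(v,x)\ge c\,G(o,y_j)G(y_j,x)G(o,a)^2\ge c\,G(o,x)G(o,a)^2 .
\]
The difference $d(o,v)-d(x,v)$ is within $2C_1$ of $2j-n$, so each $v$ comes from boundedly many pairs $(j,a)$. If $|a|\le R-n-C$, then $v$ is within distance $R$ of both $o$ and $x$. Summing over $j$ and $a$ gives
\[
g(o,x)\ge c\,(n+1)\,G(o,x)\,B_{R-n-C}.
\]
Hence \eqref{tr} yields, for fixed $L$ and large $R$,
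\[
c\,B_{R-L-C}\sum_{|x|\le L}(|x|+1)G(o,x)f(o,x)\le\|f\|B_R .
\]
By (a), $B_R$ grows at most linearly, so $\limsup_RB_{R-L-C}/B_R=1$. Let $R\to\infty$ along a suitable sequence, and then let $L\to\infty$.

(d) Apply (c) to the indicator of the union of the orbits of $(o,x)$ and $(x,o)$, which has norm at most $2h$. This gives $G(o,x)\le C/(|x|+1)$. So $g_n=\max_{x\in W_n}G(o,x)$ tends to $0$. By (b), $g_{n+m}\le Cg_ng_m$, and hence the decay is exponential.

{\it Proof that $\kappa(\beta_*)=1$.} By (a), $\kappa(\beta_*)\le1$. If the inequality were strict, \eqref{rd} would give $\|G_{\beta_*}\|<\infty$. The Lebowitz inequality says that $\partial_\beta G_\Lambda\le G_\Lambda AG_\Lambda$ entrywise, where $A$ is the adjacency matrix of $\Lambda$. Testing this against the Perron vector gives $\partial_\beta\|G_\Lambda\|\le\Delta\|G_\Lambda\|^2$, uniformly in $\Lambda$. So $\|G_\beta\|<\infty$ for some $\beta>\beta_*$. Then $\sum_nb_n(\beta)<\infty$, contrary to the definition of $\beta_*$.

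{\it Proof that $\beta_c<\beta_*$.} Suppose that $\beta_*=\beta_c$. Lemma \ref{super} with $p=1$ and left-continuity give $\sum_{x\in W_n}G_{\beta_*}(o,x)\le C$. Together with (d) this gives $\kappa(\beta_*)<1$, a contradiction.

{\it Proof that $\kappa(\beta)<1$ for $0<\beta<\beta_*$.} By (a) and (d) it is enough to show that $G_\beta\le G_{\beta_*}^{1+c}$ for some $c=c(\beta)>0$. This is a standard steepness estimate (compare \cite[Section 2.5]{Gr}), and we include the proof.

Let $\phi$ be the FK--Ising measure on $\Lambda$ with $p=1-e^{-2\beta}$, and let $\mathcal A=\{o\leftrightarrow x\}$, so that $\phi(\mathcal A)=G_\Lambda(o,x)$. Sample $\xi'\sim\phi(\cdot|\mathcal A)$ and $\xi\sim\phi$ edge by edge from the same uniform variables. Let $a_e$ and $a_e^0$ be the probabilities that $e$ is open under $\phi(\cdot|\mathcal A)$ and under $\phi$, both conditioned on the earlier coordinates of $\xi'$. The FKG property gives $a_e\ge a_e^0$, $\xi'\ge\xi$ and $\E(\xi'_e-\xi_e)\ge\E(a_e-a_e^0)$. Moreover $a_e^0\in[p/(2-p),p]$. The chain rule for relative entropy gives
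\[
\log\frac1{\phi(\mathcal A)}\le\sum_e\E\frac{(a_e-a_e^0)^2}{a_e^0(1-a_e^0)}\le C\sum_e\E(\xi'_e-\xi_e)=Cp(1-p)\,\partial_p\log\phi(\mathcal A).
\]
Integrate from $\beta$ to $\beta_*$ and let $\Lambda\uparrow V$.
\end{proof}

\section{Conditions for non-extremality}

The following statement holds for the Potts model with any number of states. On a Cayley tree it reduces to the Kesten--Stigum bound used in \cite[Section 4]{KR}.

\begin{thm}\label{ks}
Let $\nu$ be a $\Gamma$-invariant extreme Gibbs measure of the $q$-state Potts model on a hyperbolic lattice, and let $\psi:\{1,\dots,q\}\to[-1,1]$. Then
\[
\sum_{x\in W_n}\Cov_\nu\big(\psi(\s_o),\psi(\s_x)\big)^2\le C(n+1)^{2r}.
\]
In particular, the free Ising state is not extreme for $\beta>\beta_*$.
\end{thm}

\begin{proof}
Write $K(x,y)=\Cov_\nu(\psi(\s_x),\psi(\s_y))$, and put
\[
\xi_x=\psi(\s_x)-\nu\big(\psi(\s_x)\mid\s_y,\ d(x,y)>R\big).
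\]
By the Markov property, $\xi_x$ depends only on the spins within distance $R+1$ of $x$. It is orthogonal to every function of the spins at distance greater than $R$ from $x$. So $K_R(x,y)=\nu(\xi_x\xi_y)$ is an invariant positive semidefinite kernel of finite range, with $K_R(o,o)\le1$.

Tail triviality gives $K_R\to K$ pointwise as $R\to\infty$. By \eqref{tr}, $\langle f,K\rangle\le\|f\|$ for every invariant $f$ of finite range. Take $f(x,y)=K(x,y)\mathbf 1\{d(x,y)=n\}$. Then \eqref{rd} gives $\langle f,f\rangle\le C(n+1)^r\langle f,f\rangle^{1/2}$, which is the claim.
\end{proof}

\section{Conditions for extremality}

{\bf 5.1. Main results.}

\begin{thm}\label{main}
Let $X$ be a hyperbolic lattice, so that $\beta_c<\beta_*<\infty$.
\begin{itemize}
\item[(a)] The free Ising state $\mu_\beta$ is extreme if and only if $\kappa(\beta)\le1$, that is, if and only if $\beta\le\beta_*$.
\item[(b)] For $\beta<\beta_*$ the extreme Gibbs measures are exactly the limit states.
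\item[(c)] If $\beta>\beta_*$ and $\inf_xG_\beta(o,x)=0$, then the extreme decomposition of $\mu_\beta$ has no atoms.
\end{itemize}
\end{thm}

For Potts models on Cayley trees, a dichotomy of the type (c) was proved in \cite{JL}. Part (b) is a case of the next statement, which needs neither symmetry nor hyperbolicity.

\begin{thm}\label{bub}
Let $X$ be any connected locally finite graph. If $\sum_xG_\beta(o,x)^2<\infty$, then every limit state is extreme.
\end{thm}

In the plane we obtain the whole phase diagram of the free state. Let $\mu_\beta^\pm$ denote the plus and minus states.

\begin{thm}\label{plane}
Let $X$ be the graph of a regular tiling of the hyperbolic plane. There are thresholds $0<\beta_c<\beta_*<\beta_u<\infty$ such that:
\begin{itemize}
\item[1.] for $\beta\le\beta_c$ the Gibbs measure is unique;
\item[2.] for $\beta_c<\beta\le\beta_*$ the measures $\mu_\beta,\mu_\beta^+,\mu_\beta^-$ are distinct and extreme;
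\item[3.] for $\beta_*<\beta<\beta_u$ the extreme decomposition of $\mu_\beta$ has no atoms;
\item[4.] for $\beta\ge\beta_u$ we have $\mu_\beta=\frac12(\mu_\beta^++\mu_\beta^-)$.
\end{itemize}
\end{thm}

Items 1 and 4 follow from known results, as explained in 5.5. What is new is the description of the range between them.

\medskip
{\bf 5.2. Revealing spins.}
Let $\nu$ be a limit state on any connected locally finite graph. For a finite or infinite set $A\subset V$ put
\[
I(A)=\Var_\nu\,\nu(\s_o\mid\s_A),\qquad K_A(x,y)=\nu\big(\Cov_\nu(\s_x,\s_y\mid\s_A)\big).
\]
The function $I$ is nondecreasing in $A$.

\begin{lemma}\label{rev}
We have $0\le K_A\le G$ entrywise, and for $A\subset A'$,
\[
I(A')-I(A)\le\sum_{y\in A'\setminus A}G(o,y)K_A(o,y).
\]
\end{lemma}

\begin{proof}
Let $A$ be finite and $y\notin A$. Put
\[
D_x=\tfrac12\big(\nu(\s_x\mid\s_A,\s_y=1)-\nu(\s_x\mid\s_A,\s_y=-1)\big),\qquad v=\Var_\nu(\s_y\mid\s_A).
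\]
In finite volume, conditioning on $\s_A$ deletes the vertices of $A$ and adds external fields. So FKG, Theorem \ref{dss} and Griffiths' inequality give $0\le D_x\le G(x,y)$, and these bounds pass to the limit.

Revealing $\s_y$ changes the conditional mean of $\s_x$ by $D_x\,(\s_y-\nu(\s_y\mid\s_A))$. Consequently
\[
K_A(x,y)=\nu(D_xv)\in[0,G(x,y)],\qquad K_A(x,x')-K_{A\cup\{y\}}(x,x')=\nu(D_xD_{x'}v)\ge0,
\]
and
\[
I(A\cup\{y\})-I(A)=\nu(D_o^2v)\le G(o,y)K_A(o,y).
\]
Adding the points of $A'\setminus A$ one at a time proves the lemma for finite sets. Martingale convergence extends it first to infinite $A$ with $A'\setminus A$ finite, and then to all $A'$.
\end{proof}

\begin{lemma}\label{tail}
If the conditional mean of every $\s_x$ given the tail $\s$-algebra is a.s.\ constant, then $\nu$ is extreme.
\end{lemma}

\begin{proof}
Let $F$ depend on the spins in a finite set $W$. For large $M$ and $S=M\sum_{x\in W}\s_x$, both $S+F$ and $S-F$ are increasing. For finite $A$ their conditional means given $\s_A$ are increasing in $\s_A$, and so they are positively correlated. This says that
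\[
\Var_\nu\nu(F\mid\s_A)\le\Var_\nu\nu(S\mid\s_A).
\]
Let $A\uparrow V\setminus V_R$ and then $R\to\infty$. The right side tends to $0$, so the tail is trivial.
\end{proof}

{\bf 5.3. Proof of Theorem \ref{bub}.}
Lemma \ref{rev} with $A=\emptyset$ gives
\[
I(V\setminus V_R)\le\sum_{|y|>R}G(o,y)^2\longrightarrow0 .
\]
By \eqref{gr} the hypothesis does not depend on the root. So Lemma \ref{tail} applies. \qed

\medskip
{\bf 5.4. Proof of Theorem \ref{main}.}
For $\beta<\beta_*$ we have $\kappa(\beta)<1$, so Theorem \ref{bub} gives (b) and the extremality of $\mu_\beta$. For $\beta>\beta_*$, Theorem \ref{ks} gives non-extremality. It remains to treat $\beta=\beta_*$ and to prove (c).

{\it The threshold.} Let $U_x$, $x\in V$, be uniform on $[0,1]$, independent of each other and of the spins. Put $A_t=\{x:U_x\le t\}$. For $\nu=\mu_\beta$ with $\beta\le\beta_*$, define
\[
M_\beta(t)=\E\,I(A_t),\qquad \bar K_t=\E\,K_{A_t}.
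\]
The kernel $\bar K_t$ is invariant and positive semidefinite, and $0\le\bar K_t\le G_{\beta_*}$ entrywise.

For finitely supported $\psi$, estimate $\sum_x\psi_x\s_x$ by $t^{-1}\sum_{x\in A_t}\psi_x\s_x$. The mean square error is at most $t^{-1}\sum_x\psi_x^2$, and the conditional mean does at least as well. Hence $\|\bar K_t\|\le1/t$. Split the next sum at $|y|=t^{-1/2}$. Using Theorem \ref{two}(a) inside and Theorem \ref{two}(c) outside,
\begin{equation}\label{key}
\sum_yG_{\beta_*}(o,y)\bar K_t(o,y)\le Ct^{-1/2}+Ct^{1/2}\|\bar K_t\|\le Ct^{-1/2},
\end{equation}
uniformly in $\beta\le\beta_*$.

Let $t\le1/2$. Given $A_t$, a vertex outside $A_t$ lies in $A_{2t}$ with probability at most $2t$. So Lemma \ref{rev} and \eqref{key} give
\[
M_\beta(2t)-M_\beta(t)\le C\sqrt t .
\]
If $\beta<\beta_*$, then $M_\beta(t)\le t\sum_nb_n(\beta)$, which tends to $0$ with $t$. Summing over dyadic scales, we obtain
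\begin{equation}\label{sq}
M_\beta(t)\le C\sqrt t ,
\end{equation}
with $C$ independent of $\beta<\beta_*$.

The quantity $\E\,I(A_t\cap V_R)$ is a continuous function of the marginal of $\mu_\beta$ on $V_R$, and so it is left-continuous in $\beta$. It increases to $M_\beta(t)$ as $R\to\infty$. Therefore \eqref{sq} also holds at $\beta_*$.

Now let $\beta=\beta_*$. By Lemma \ref{rev},
\[
I(V\setminus V_R)\le\E\,I\big(A_t\cup(V\setminus V_R)\big)\le M_{\beta_*}(t)+\sum_{|y|>R}G(o,y)\bar K_t(o,y).
\]
The series converges by \eqref{key}. Letting $R\to\infty$ and then $t\to0$ gives $I(V\setminus V_R)\to0$. By transitivity and Lemma \ref{tail}, $\mu_{\beta_*}$ is extreme.

{\it Part (c).} The measure $\mu_\beta$ is obtained by giving independent uniform signs to the clusters of the free FK--Ising measure, which is tail trivial and hence mixing \cite{Gr,HJL}. Choose $\gamma_n\in\Gamma$ with $G(o,\gamma_no)\to0$. By \eqref{gr}, for every finite $W$ the probability that $W$ is connected to $\gamma_nW$ tends to $0$. It follows that
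\[
\mu_\beta(B\cap\gamma_nB)\to\mu_\beta(B)^2
\]
for cylinder events $B$, and then for all events by approximation.

Suppose that the extreme decomposition has an atom of mass $m>0$, and let $B$ be the corresponding tail event. Each translate of $B$ is either equal to $B$ or disjoint from it, up to null sets. Thus $m^2\in\{0,m\}$, so $m=1$ and $\mu_\beta$ is extreme. This contradicts (a). \qed

\medskip
{\bf 5.5. Proof of Theorem \ref{plane}.}
We quote three facts.
\begin{itemize}
\item[(i)] On $X$ and on the dual tiling $X^\dagger$ the Gibbs measure is unique at the critical point \cite{Hu2}.
\item[(ii)] The dual of the free FK--Ising measure on $X$ is a wired FK--Ising measure on $X^\dagger$, and the numbers of infinite clusters in the two are a.s.\ $(1,0)$, $(0,1)$ or $(\infty,\infty)$ \cite{BS,HJL}.
\item[(iii)] If an invariant ergodic insertion-tolerant percolation on $X$ has more than one infinite cluster, then the infimum of its connection probabilities is zero \cite{LS}.
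\end{itemize}
Item 1 follows from (i), and item 2 from Theorem \ref{main}(a).

Let $\beta_u$ be dual to the critical point of $X^\dagger$. If $\beta\ge\beta_u$, then by (i) the dual wired measure has no infinite cluster, and so it equals the dual free measure. Hence the free and wired measures on $X$ coincide, and by (ii) they have exactly one infinite cluster. This gives item 4, and FKG gives $\inf_xG_\beta(o,x)>0$. Comparing with Theorem \ref{two}(d), we get $\beta_*<\beta_u$.

If $\beta<\beta_u$, the dual measure has an infinite cluster. By (ii) and (iii), $\inf_xG_\beta(o,x)=0$. Item 3 now follows from Theorem \ref{main}(c). \qed

\begin{rk}
Theorems \ref{ks} and \ref{bub} do not use hyperbolicity beyond \eqref{rd}. So on any Cayley graph with the rapid decay property the free Ising state is extreme when $\limsup b_n^{1/n}<1$, and is not extreme when $\limsup b_n^{1/n}>1$. We do not know whether the bubble condition of Theorem \ref{bub} locates the threshold on every Cayley graph. Nor do we know whether the range in Theorem \ref{main}(c) is nonempty on every hyperbolic lattice.
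\end{rk}

\end{document}
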